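\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sk}{sk}
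\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The space of negatively curved metrics on a closed 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the space of negatively curved metrics on a closed 3-manifold is empty or contractible. It deformation retracts onto the space of hyperbolic metrics, equivariantly for the full diffeomorphism group.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a closed manifold $M$, let $\Met^{<0}(M)$ be the space of Riemannian metrics of negative sectional curvature, with the $C^\infty$ topology. The first question about this space appears in the problem list of Burns--Katok \cite[Question 7.1]{BK}.

\begin{qu}[Burns--Katok]\label{q:main}
Let $M$ be a closed manifold that admits a negatively curved metric. Is $\Met^{<0}(M)$ path connected?
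\end{qu}

In dimension 2 the space is contractible, by work of Hamilton \cite{hamilton} and Earle--Eells \cite{EE}. In dimensions at least 10, Farrell--Ontaneda \cite{FO} showed that it always has infinitely many components.

In dimension 3, geometrization \cite{perelman} supplies a hyperbolic metric, but it does not join a given negatively curved metric to a hyperbolic one inside $\Met^{<0}(M)$. We answer Question \ref{q:main} in this dimension and determine the whole homotopy type.

\begin{thm}[Contractibility]\label{thm:main}
Let $M$ be a closed $3$-manifold that admits a negatively curved metric. Then $\Met^{<0}(M)$ is contractible.
\end{thm}

Let $\Hyp(M)\subset\Met^{<0}(M)$ be the subspace of metrics of constant curvature $-1$. When it is nonempty, it is contractible by the Smale conjecture for hyperbolic 3-manifolds; see Gabai \cite{gabai} and Bamler--Kleiner \cite[Thm.\ 1.2]{bamler-kleiner}. So Theorem \ref{thm:main} follows from the next statement, which is what we prove.

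\begin{thm}[Equivariant retraction]\label{thm:retract}
For every closed $3$-manifold $M$, there is a $\Diff(M)$-equivariant strong deformation retraction of $\Met^{<0}(M)$ onto $\Hyp(M)$.
\end{thm}

The proof of Theorem \ref{thm:retract} uses neither the Ricci flow nor geometrization. In particular, it gives a new proof that a closed negatively curved 3-manifold has a hyperbolic metric.

Equivariance connects Theorem \ref{thm:retract} with Nielsen realization. Schoen--Yau \cite{schoen-yau} asked whether, for $M$ nonpositively curved, every finite subgroup of $\Out(\pi_1M)$ is induced by isometries of some nonpositively curved metric. Tshishiku--Zou \cite{TZ} recently proved this for orientation-preserving subgroups in dimension 3, by showing that orientation-preserving finite group actions preserve such a metric. For hyperbolic $M$, invariant hyperbolic metrics exist by Dinkelbach--Leeb \cite{DL}. These theorems produce one fixed point in a space of metrics. In negative curvature, Theorem \ref{thm:retract} describes the entire fixed set. Write $\mathcal T^{<0}(M)$ for the quotient of $\Met^{<0}(M)$ by the group of diffeomorphisms homotopic to the identity.

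\begin{cor}[Fixed sets and quotients]\label{cor:main}
Let $M$ be a closed $3$-manifold that admits a negatively curved metric.
\begin{enumerate}
\item For every finite group $G<\Diff(M)$, the space of $G$-invariant negatively curved metrics deformation retracts onto the space of $G$-invariant hyperbolic metrics.
\item The Teichm\"uller space $\mathcal T^{<0}(M)$ contracts $\Out(\pi_1M)$-equivariantly to a point. Hence the fixed set of each subgroup of $\Out(\pi_1M)$ is contractible, and so is the moduli space $\Met^{<0}(M)/\Diff(M)$.
\end{enumerate}
\end{cor}

\subsection{Previous work related to Theorem \ref{thm:main}}

The main approach to Theorem \ref{thm:main} has been the cross curvature flow of Chow--Hamilton \cite{CH}. They conjectured that this flow, suitably normalized, carries every negatively curved metric on a closed 3-manifold to a hyperbolic metric, and they proved monotonicity formulas in support. Contractibility of $\Met^{<0}(M)$ is recorded as a consequence of their conjecture by DeBlois--Knopf--Young \cite{DKY} and by Bryan--Ivaki--Scheuer \cite{BIS}.

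The flow exists for a short time \cite{CH,buckland}. It converges if the initial metric is close to a hyperbolic one \cite{KY}, or if the universal cover embeds isometrically as a cocompact convex hypersurface of Minkowski space \cite{ACFM}. Long-time existence is claimed in the preprint \cite{liao}, but the later survey \cite{BIS} treats the conjecture as open. Our deformation is a different one, and we make no claim about the cross curvature flow.

There are also perturbative results, which find a hyperbolic metric near a sufficiently pinched metric under additional geometric or integral bounds; see Ye \cite{ye} and Hamenst\"adt--J\"ackel \cite{HJ}. Theorem \ref{thm:main} has no pinching hypothesis.

\subsection{About the proof of Theorem \ref{thm:retract}}

A metric on a 3-manifold is negatively curved exactly when its Einstein tensor is positive definite. We move through solutions of an Einstein equation whose right-hand side is positive definite for algebraic reasons. Fix a negatively curved metric $\gamma$ and a number $t$. The unknowns are a metric $g$ and a homotopy equivalence $f:(M,g)\to(M,\gamma)$ with $t^2f^*\gamma<g$, and the equations say that $(g,f)$ is a critical point of
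\begin{equation}\label{eqn:F}
\cF_t(g,f)=\int_M\Big(\scal_g+2\det\big(I-t^2\,df^Tdf\big)\Big)\,dv_g .
\end{equation}
Every critical metric has curvature in $[-2,0)$, and for $t=0$ it is hyperbolic. On the other hand, every negatively curved metric, once scaled up, is critical for $t=1$, $f=\id$ and a suitable $\gamma$ (Lemma \ref{lem:start}). The retraction follows this critical point as $t$ decreases from $1$ to $0$. The determinant in (\ref{eqn:F}) is chosen for two reasons.

\paragraph{Rigidity of solutions.}
Every critical point is nondegenerate modulo diffeomorphisms (Proposition \ref{prop:rigid}). To see this we vary an orthonormal frame instead of the metric. Diffeomorphisms and rotations of the frame provide six free functions, which we use to remove the skew-symmetric parts of two matrices in the second variation. In this gauge the Hessian of $\cF_t$ is negative on any nonzero solution of the linearized equations, so there is no such solution. Consequently the path of critical points is unique and depends continuously on its starting point.

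\paragraph{Compactness of solutions.}
The logarithm of the determinant satisfies a Bochner formula (Lemma \ref{lem:bochner}). Its only unfavorable term is the curvature of $g$ multiplied by a possibly large factor, and the Einstein equation cancels that factor exactly. This one formula keeps the system uniformly elliptic, gives a Liouville theorem from which all higher estimates follow, and combines with the monotonicity of $\cF_t$ to bound the volume. Collapse is excluded for $t>0$ because $f$ is Lipschitz, and at $t=0$ by Thurston's Dehn filling theorem.

\medskip
Several ingredients have well-known models. The rigidity statement extends Calabi--Weil rigidity \cite{weil}, which is the case $t=0$; compare Koiso \cite{koiso}. The frame computation is the first-order formalism of 3-dimensional gravity \cite{witten}. Metrics are coupled to harmonic maps in M\"uller's flow \cite{muller}. Chow--Hamilton \cite{CH} read the Bianchi identity as a harmonic map equation, and their evolution equation for the determinant of the Einstein tensor resembles our Bochner formula.

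\paragraph{Conventions.}
The manifold $M$ is closed, connected and 3-dimensional, and need not be orientable. Metrics and maps are smooth. We identify symmetric 2-tensors with endomorphisms using $g$, and $A^T$ is the adjoint of $A$. The Laplacian is $\Delta=\tr\nabla^2$. Unmarked integrals are over $M$ with respect to $dv_g$.

\section{The Einstein equation coupled to a map}\label{sec:system}

In this section we write down the critical point equations for (\ref{eqn:F}) and show that, up to scale, every negatively curved metric solves them.

\subsection{The equations}

Let $P=\Ric-\frac12\scal\cdot I$ be the Einstein tensor of $g$. For a unit vector $v$, the sectional curvature of the plane $v^\perp$ is $-\langle Pv,v\rangle$. Also $\scal=-2\tr P$ and $\Ric=P-(\tr P)I$.

Fix $\gamma\in\Met^{<0}(M)$ and $t\in\R$. A pair consisting of a metric $g$ and a homotopy equivalence $f:(M,g)\to(M,\gamma)$ is \emph{admissible} if $t^2f^*\gamma<g$. For such a pair, set
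\[
p=t\,df,\qquad H=I-p^Tp,\qquad L=\det H,\qquad u=-\tfrac12\log L\ge0 .
\]
At any point we can choose orthonormal bases $e_i$ of the source and $\bar e_i$ of the target with $pe_i=s_i\bar e_i$ and $1>s_1\ge s_2\ge s_3\ge0$. Pointwise computations are made in these bases. We write
\[
\lambda_i=\frac1{1-s_i^2},\qquad \mu_i=\lambda_i-1=\lambda_is_i^2,\qquad f_i=df(e_i),\qquad f_{ij}=\nabla df(e_i,e_j),
\]
and $H^{ij}$ denotes the entries of $H^{-1}$. Define
\[
T=L\,(2H^{-1}-I),\qquad \cE=\Div(L\,df\,H^{-1})=\sum_{i,j}\nabla_i(LH^{ij}f_j).
\]
Since $L\,dv_g=\det(g-t^2f^*\gamma)(\det g)^{-1/2}\,dx$ in coordinates, the first variation of $\cF_t$ in the direction $(\dot g,\dot f)=(k,W)$ is
\begin{equation}\label{eqn:first}
\int\langle T-P,k\rangle+4t^2\langle\cE,W\rangle .
\end{equation}
We call an admissible pair a \emph{solution} for $(\gamma,t)$ if
\begin{equation}\label{eqn:system}
P=T\qquad\text{and}\qquad\cE=0 .
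\end{equation}
For $t=0$ this says that $g$ is hyperbolic and $f$ is harmonic. A diffeomorphism $\psi$ takes a solution $(g,f)$ to the solution $\psi^*(g,f)=(\psi^*g,f\circ\psi)$.

For a solution, the curvature of the plane spanned by $e_i,e_j$ is
\begin{equation}\label{eqn:K}
K_{ij}=-(1+s_k^2)(1-s_i^2)(1-s_j^2),\qquad\{i,j,k\}=\{1,2,3\}.
\end{equation}
These numbers are the eigenvalues of $-P$, so all sectional curvatures lie in $[-2,0)$.

\begin{lem}\label{lem:basic}
The following hold for every admissible pair.
\begin{enumerate}
\item $\Div T=2t^2\langle\cE,df\rangle$.
\item $\cE=0$ if and only if $f$ is harmonic for the metric $\hat g=L\,g(H\cdot,\cdot)$ on the source.
\item With $\tau=\sum H^{ij}f_{ij}$, we have
\begin{equation}\label{eqn:E}
\cE=L\,(I-pp^T)^{-1}\big(\tau-df(\nabla u)\big).
\end{equation}
\item As an operator on $f$, $\cE$ is strongly elliptic. Its principal symbol at a covector $\xi$ is symmetric and at least $L^2|\xi|^2$.
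\end{enumerate}
\end{lem}

\begin{proof}
The integral $\int L$ is unchanged by diffeomorphisms, so its first variation vanishes on $(k,W)=(\mathcal L_Xg,df(X))$. This gives (1). For (2), note that $\hat g^{-1}dv_{\hat g}=LH^{-1}dv_g$.

Differentiating $H$ gives $u_j=t^2\sum_i\lambda_i\langle f_{ij},f_i\rangle$ and $\sum_i\nabla_iH^{ij}=\lambda_j(t^2\langle\tau,f_j\rangle+u_j)$. As $\nabla L=-2L\nabla u$, we get
\[
\cE=L\Big(\tau+\sum_j\lambda_j\big(t^2\langle\tau,f_j\rangle-u_j\big)f_j\Big),
\]
which is (3). From this expression the symbol is symmetric, with quadratic form
\[
W\mapsto L\Big[\Big(\sum\lambda_i\xi_i^2\Big)\Big(\sum\lambda_iW_i^2\Big)-\Big(\sum\lambda_is_i\xi_iW_i\Big)^2\Big].
\]
By Cauchy--Schwarz this is at least $L(1-s_1^2)|\xi|^2|W|^2\ge L^2|\xi|^2|W|^2$.
\end{proof}

\subsection{Starting from a given negatively curved metric}

\begin{lem}[Initial solution]\label{lem:start}
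There are continuous maps $\eps:\Met^{<0}(M)\to(0,\infty)$ and $\gamma:\Met^{<0}(M)\to\Met^{<0}(M)$, the first $\Diff(M)$-invariant and the second equivariant, such that $(\eps(g)^{-2}g,\id)$ is a solution for $(\gamma(g),1)$. If $g$ is hyperbolic, then $\gamma(g)$ is a constant multiple of $g$.
\end{lem}

\begin{proof}
For a positive definite matrix $P$, consider the equation
\[
\det(P+\eps mI)=8m^2
\]
in the real unknown $m$. At $\eps=0$ it has a unique positive root, which is simple. So for $P$ in a compact set and $\eps$ small, the smallest positive root $m(\eps,P)$ is a smooth function, invariant under orthogonal conjugation of $P$. Apply this pointwise to the Einstein tensor of $g$, and for small $\eps>0$ put
\[
H=2\eps m\,(P+\eps mI)^{-1},\qquad \gamma=\eps^{-2}g\big((I-H)\cdot,\cdot\big).
\]
Then $H>0$, $\det H=\eps^3m$, and $(\det H)(2H^{-1}-I)=\eps^2P$. The right side is the Einstein endomorphism of $\eps^{-2}g$.

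The function $\Lambda(g)=\max_M(|P^{-1}|+|P|+|\nabla P|+|\nabla^2P|)$ is continuous and $\Diff(M)$-invariant. For $\eps$ below a threshold depending only on an upper bound $\Lambda$ for $\Lambda(g)$, the tensor $H$ is defined and $\|H\|_{C^2(g)}\le C(\Lambda)\eps$. After lowering the threshold, $\gamma$ is a negatively curved metric. Take $\eps(g)$ to be a positive continuous function of $\Lambda(g)$ below the threshold.

The pair $(\eps^{-2}g,\id)$ is now admissible for $(\gamma,1)$ and satisfies the first equation in (\ref{eqn:system}). The Einstein tensor is divergence free and $df$ is invertible, so the second equation follows from Lemma \ref{lem:basic}(1). If $P=I$, then $H$ is a constant multiple of $I$.
\end{proof}

\section{Rigidity and local continuation of solutions}\label{sec:rigid}

The goal of this section is Proposition \ref{prop:local}, which says that solutions can be continued uniquely in $t$ for a short time. It rests on the following linear statement.

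\begin{prop}[Infinitesimal rigidity]\label{prop:rigid}
Let $(g,f)$ be a solution for $(\gamma,t)$. If $(k,W)$ solves the linearization of (\ref{eqn:system}) at $(g,f)$, with $\gamma$ and $t$ fixed, then $(k,W)=(\mathcal L_Xg,df(X))$ for a unique vector field $X$.
\end{prop}

Uniqueness holds because a closed negatively curved manifold has no nonzero Killing fields. The only global property of $f$ that we use is surjectivity. So we may pull everything back to the orientation cover of the source, since the field $X$ found there descends by uniqueness. Until the proposition is proved, we assume that the source is oriented.

\subsection{Varying the frame}

Let $\times$ be the cross product of $g$. The curvature tensor of $g$ is
\[
R(X,Y)Z=F(X,Y)\times Z,\qquad\text{where}\quad F(X,Y)=P(X\times Y).
\]
We view an endomorphism field $\kappa$ of $TM$ as a $TM$-valued 1-form. Its skew part is recorded by the vector field $\sk\kappa=\sum e_i\times\kappa e_i$, which satisfies
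\[
\langle\sk\kappa,Y\times Z\rangle=\langle\kappa Y,Z\rangle-\langle\kappa Z,Y\rangle,\qquad \sk(\nabla X)=\curl X,\qquad\sk(V\times\cdot)=2V .
\]
For endomorphism fields $a,b$, define the 2-form $(a\times b)(Y,Z)=aY\times bZ-aZ\times bY$. Since
\begin{equation}\label{eqn:cross}
(a\times I)(Y,Z)=\big((\tr a)I-a^T\big)(Y\times Z),
\end{equation}
each $\kappa$ determines a unique endomorphism field $a=a(\kappa)$ with
\begin{equation}\label{eqn:torsion}
d^\nabla\kappa+a\times I=0 .
\end{equation}

\begin{lem}\label{lem:frame}
Let $a=a(\kappa)$.
\begin{enumerate}
\item $\Div(\sk\kappa)=-2\tr a$.
\item For a function $\varphi$ and vector fields $V,X$,
\[
a(\varphi I)=\nabla\varphi\times\cdot\,,\qquad a(V\times\cdot)=-\nabla V,\qquad a(\nabla X)=P(X\times\cdot).
\]
\item If $g_\eps=g\big((I+\eps\kappa)\cdot,(I+\eps\kappa)\cdot\big)$, then
\[
\frac{d^2}{d\eps^2}\Big|_{\eps=0}\int_M\scal_{g_\eps}dv_{g_\eps}=2\int(\tr a)^2-\tr(a^2).
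\]
\end{enumerate}
\end{lem}

\begin{proof}
The 2-form $\langle\kappa\wedge I\rangle$ is dual to $\sk\kappa$. Since $d^\nabla I=0$, its exterior derivative is $\langle d^\nabla\kappa\wedge I\rangle$, which equals $-2(\tr a)\,dv_g$ by (\ref{eqn:cross}) and (\ref{eqn:torsion}). This is (1). The first two formulas in (2) follow by substitution in (\ref{eqn:torsion}). For the third, $d^\nabla(\nabla X)(Y,Z)=R(Y,Z)X$, so (\ref{eqn:torsion}) with $a=F(X,\cdot)$ is the first Bianchi identity.

For (3), the isometry $e=I+\eps\kappa:(TM,g_\eps)\to(TM,g)$ carries the Levi-Civita connection of $g_\eps$ to a metric connection $\nabla_Y+a_\eps Y\times\cdot\,$. Vanishing of the torsion reads $d^\nabla e+a_\eps\times e=0$, so $a_\eps=\eps a+\eps^2a_2+O(\eps^3)$ for some $a_2$. The curvature form of this connection is $F_\eps=F+d^\nabla a_\eps+\frac12a_\eps\times a_\eps$, and $\scal_{g_\eps}dv_{g_\eps}=-2\langle e\wedge F_\eps\rangle$. The coefficient of $\eps^2$ in $\langle e\wedge F_\eps\rangle$ is
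\[
\langle I\wedge d^\nabla a_2\rangle+\langle\kappa\wedge d^\nabla a\rangle+\tfrac12\langle I\wedge(a\times a)\rangle .
\]
Put $D=(\tr a)^2-\tr(a^2)$. The first term is exact. Up to an exact form, the second is $\langle d^\nabla\kappa\wedge a\rangle=-D\,dv_g$. The third is $\frac12D\,dv_g$. So the coefficient of $\eps^2$ in the total scalar curvature is $\int D$.
\end{proof}

\subsection{The second variation}

Fix a solution $(g,f)$. We describe a variation $(k,W)$ by a pair $(\kappa,W)$ with $\kappa+\kappa^T=k$, and we set
\[
\omega=t\,\nabla W,\qquad\Theta=\kappa-p^T\omega .
\]
Let $\cR$ be the symmetric tensor with $\cR(Y,Y)=\langle R^\gamma(df(Y),W)W,df(Y)\rangle$. It is negative semidefinite because $\gamma$ is negatively curved.

Since $(g,f)$ is critical, the Hessian of $\cF_t$ can be computed along any path. We use $g_\eps$ as in Lemma \ref{lem:frame} and $f_\eps=\exp_f(\eps W)$. Let $h_\eps$ be the endomorphism that represents $g_\eps-t^2f_\eps^*\gamma$ with respect to $g$. By the Jacobi equation, at $\eps=0$ we have
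\[
h=H,\qquad\dot h=\Theta+\Theta^T,\qquad\ddot h=2(\kappa^T\kappa-\omega^T\omega+t^2\cR).
\]
Along the path, $L\,dv$ equals $\det h_\eps\cdot\det(I+\eps\kappa)^{-1}dv_g$. If $\Theta$ is symmetric, the logarithm of this density has first derivative $\ell$ and second derivative $-\cN+2t^2\tr(H^{-1}\cR)$, where
\begin{align*}
\ell&=2\tr(H^{-1}\Theta)-\tr\kappa,\\
\cN&=4\tr\big((H^{-1}\Theta)^2\big)-2\tr\big(H^{-1}(\kappa^T\kappa-\omega^T\omega)\big)-\tr(\kappa^2).
\end{align*}
Put $\cQ=\ell^2-\cN$. With Lemma \ref{lem:frame}(3), we obtain for all pairs with $\Theta$ symmetric
\begin{equation}\label{eqn:hessian}
\tfrac12\operatorname{Hess}\cF_t(k,W)=\int(\tr a)^2-\tr(a^2)+L\,\cQ(\kappa,\omega)+2t^2L\tr(H^{-1}\cR).
\end{equation}

\begin{lem}[$\cQ$ is Lorentzian]\label{lem:lorentz}
Fix a point of $M$, and regard $\cQ$ as a quadratic form on the vector space of pairs of linear maps $(\kappa,\omega)$ for which $\Theta$ is symmetric. Then $\cQ$ is negative definite on the $\cQ$-orthogonal complement of $(I,0)$.
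\end{lem}

\begin{proof}
We first show that $\cN$ is positive definite. Let $\kappa_{ij}=\langle e_i,\kappa e_j\rangle$ and $\omega_{ij}=\langle\bar e_i,\omega e_j\rangle$, and define
\[
A_{ij}=\sqrt{\lambda_i\lambda_j}\,(\kappa_{ij}-s_i\omega_{ij}),\qquad B_{ij}=\sqrt{\lambda_i\lambda_j}\,(\omega_{ij}-s_i\kappa_{ij}).
\]
The matrices $A,B$ determine $\kappa,\omega$, and $A=H^{-1/2}\Theta H^{-1/2}$ is symmetric. We have
\[
A_{ij}^2-B_{ij}^2=\lambda_j(\kappa_{ij}^2-\omega_{ij}^2),\qquad A_{ij}+s_iB_{ij}=\sqrt{\lambda_j/\lambda_i}\;\kappa_{ij}.
\]
Thus $\kappa$ is conjugate to the matrix $(A_{ij}+s_iB_{ij})$, and by Cauchy--Schwarz
\[
\tr(\kappa^2)\le\sum_{i,j}(A_{ij}+s_iB_{ij})^2\le(1+s_1^2)(|A|^2+|B|^2).
\]
Therefore
\[
\cN=4|A|^2-2(|A|^2-|B|^2)-\tr(\kappa^2)\ge(1-s_1^2)(|A|^2+|B|^2).
\]
In particular $\cQ$ is negative definite on the hyperplane $\ker\ell$.

Next let $\rho_i=2\lambda_i-1\ge1$. At $(I,0)$ we have $\ell=\sum\rho_i$ and $\cN=\sum(\rho_i^2+\rho_i-1)$, so
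\[
\cQ(I,0)=2\sum_{i<j}\rho_i\rho_j-\sum_i\rho_i+3>0 .
\]
If a nonzero vector orthogonal to $(I,0)$ had $\cQ\ge0$, the two would span a plane on which $\cQ\ge0$. Such a plane would meet $\ker\ell$ nontrivially, which is impossible.
\end{proof}

\subsection{Choice of gauge}

Since $\nabla df$ is symmetric, the 2-form $(Y,Z)\mapsto\langle\nabla_YW,df(Z)\rangle-\langle\nabla_ZW,df(Y)\rangle$ is the exterior derivative of $\langle W,df\rangle$. Hence
\begin{equation}\label{eqn:skTheta}
\sk\Theta=\sk\kappa-\curl(t\,p^TW).
\end{equation}

\begin{lem}\label{lem:gauge}
For any pair $(\kappa,W)$ there are vector fields $X,V$ such that the pair
\[
\kappa'=\kappa+\nabla X+V\times\cdot\,,\qquad W'=W+df(X)
\]
has $\Theta'$ symmetric and $a'=a(\kappa')$ symmetric and traceless.
\end{lem}

\begin{proof}
In an eigenbasis of $P$ one checks that $\sum e_i\times P(X\times e_i)=(\tr P)X-PX=-\Ric X$. So (\ref{eqn:skTheta}) and Lemma \ref{lem:frame}(2) give
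\[
\sk\Theta'=\sk\Theta+\curl(HX)+2V,\qquad \sk a'=\sk a-\Ric X-\curl V .
\]
Put $Y=HX$ and $V=-\frac12(\sk\Theta+\curl Y)$. Then $\sk\Theta'=0$, and the condition $\sk a'=0$ becomes
\begin{equation}\label{eqn:maxwell}
\tfrac12\curl\curl Y+SY=-\sk a-\tfrac12\curl\sk\Theta,\qquad S=-\Ric\circ H^{-1}.
\end{equation}
By (\ref{eqn:system}), the positive definite endomorphisms $-\Ric$ and $H$ commute. So $S$ is symmetric and positive definite, and the Lax--Milgram theorem gives a weak solution with $Y$ and $\curl Y$ in $L^2$.

This solution is smooth. Indeed, the divergence of (\ref{eqn:maxwell}) shows that $\Div(SY)$ is smooth, and the operators $(\curl,\Div)$ and $(\curl,\Div\circ S)$ have injective symbols. If $Y\in W^{m,2}$, then elliptic regularity for the first operator gives $\curl Y\in W^{m+1,2}$, and for the second it gives $Y\in W^{m+2,2}$.

Finally, since $\sk\Theta'=0$, equation (\ref{eqn:skTheta}) shows that $\sk\kappa'$ is a curl. So $\tr a'=0$ by Lemma \ref{lem:frame}(1).
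\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
The pairs $(\mathcal L_Xg,df(X))$ solve the linearized equations. By Lemma \ref{lem:gauge}, after adding one of them we may represent $(k,W)$ by a pair $(\kappa,W)$ with $\Theta$ symmetric and $a$ symmetric and traceless. We show that then $\kappa=0$ and $W=0$.

By (\ref{eqn:first}), $(k,W)$ lies in the null space of the Hessian. Pair it with the variation $(\varphi I,0)$, using the polarization of (\ref{eqn:hessian}). Since $a(\varphi I)$ is skew and $a$ is symmetric, the terms in $a$ contribute nothing. We get
\[
\int\varphi\,L\,\cQ\big((\kappa,\omega),(I,0)\big)=0
\]
for every function $\varphi$. So $(\kappa,\omega)$ is $\cQ$-orthogonal to $(I,0)$ at every point. Pairing $(k,W)$ with itself gives
\[
0=\int-|a|^2+L\,\cQ(\kappa,\omega)+2t^2L\tr(H^{-1}\cR).
\]
By Lemma \ref{lem:lorentz} each term is nonpositive, and we conclude that $\kappa=0$, $t\nabla W=0$ and $t^2\cR=0$.

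If $t\ne0$, then $\nabla W=0$ and $\cR=0$. The same is true for $t=0$: since $k=0$, the field $W$ is a Jacobi field along the harmonic map $f$, so $\int|\nabla W|^2-\tr\cR=0$. By Sard's theorem, $df$ is invertible at some point. There $\cR=0$ forces $W=0$, because $\gamma$ is negatively curved. As $W$ is parallel, it vanishes identically.
\end{proof}

\subsection{Horizontal paths}

Let $\cS$ be the space of quadruples $(\gamma,t,g,f)$ in which $(g,f)$ is a solution for $(\gamma,t)$, with the $C^\infty$ topology. A \emph{path} is a smooth family $(g_t,f_t)$ of solutions for $(\gamma,t)$, where $\gamma$ is fixed and $t$ ranges over an interval. It is \emph{horizontal} if $\Div_{g_t}(\partial_tg_t)=0$.

Given any path, there is a unique vector field $X_t$ with $\Div(\partial_tg_t+\mathcal L_{X_t}g_t)=0$. This is because $X\mapsto\Div\mathcal L_Xg_t$ is elliptic and self-adjoint, and its kernel consists of Killing fields. The path $\psi_t^*(g_t,f_t)$ is horizontal exactly when $\partial_t\psi_t=X_t\circ\psi_t$. So every path is made horizontal by a unique family of diffeomorphisms with a prescribed value at one time, and this family depends continuously on the data.

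\begin{prop}[Local continuation]\label{prop:local}
Let $z_*=(\gamma_*,t_*,g_*,f_*)\in\cS$.
\begin{enumerate}
\item There are a neighborhood $U$ of $z_*$ in $\cS$ and an open interval $J\ni t_*$ such that each point of $U$ lies on a horizontal path defined on $J$, and these paths give a continuous map $U\times J\to\cS$.
\item Two horizontal paths through $z_*$ agree wherever both are defined.
\end{enumerate}
\end{prop}

\begin{proof}
We use DeTurck's trick \cite{deturck} in its usual form for negative Ricci curvature; cf.\ \cite{biquard}. Let $\zeta(g)$ be the tension field of $\id:(M,g)\to(M,g_*)$, and consider the system
\begin{equation}\label{eqn:deturck}
\Ric+\tfrac12\mathcal L_{\zeta(g)}g-T+(\tr T)g=0,\qquad-\cE=0 .
\end{equation}
When $\zeta(g)=0$ this is equivalent to (\ref{eqn:system}). By Lemma \ref{lem:basic}(1), applying $\Div-\frac12d\tr$ to the left side of the first equation gives
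\[
\tfrac12(\Delta+\Ric)\zeta-2t^2\langle\cE,df\rangle .
\]
For $g$ near $g_*$ the operator $\Delta+\Ric$ is negative definite. So nearby solutions of (\ref{eqn:deturck}) have $\zeta=0$ and solve (\ref{eqn:system}).

For the same reason, an element $(k,W)$ of the kernel of the linearization of (\ref{eqn:deturck}) at $z_*$ has $\dot\zeta=0$ and solves the linearization of (\ref{eqn:system}). By Proposition \ref{prop:rigid} it equals $(\mathcal L_Xg_*,df_*(X))$. Then $0=\dot\zeta=-(\Delta+\Ric)X$, so $X=0$. Thus the linearization is injective.

The first equation in (\ref{eqn:deturck}) has order one in $f$, and the second has order one in $g$. So the principal symbol is block diagonal, and the system is strongly elliptic by Lemma \ref{lem:basic}(4). Hence the linearization has index zero and is an isomorphism $C^{2,\alpha}\to C^\alpha$. The implicit function theorem gives, for $(\gamma,t)$ near $(\gamma_*,t_*)$, a unique solution $\Sigma(\gamma,t)$ of (\ref{eqn:deturck}) near $(g_*,f_*)$. By elliptic regularity it is smooth on $M$ and in $t$, and all its derivatives depend continuously on $\gamma$.

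The Jacobi operator $\Delta+\Ric$ of the identity map is invertible. So for $g$ near $g_*$ there is a harmonic diffeomorphism $\psi_g:(M,g)\to(M,g_*)$, depending smoothly on $g$, with $\psi_{g_*}=\id$. The pushforward of $g$ by $\psi_g$ has $\zeta=0$. Therefore every $(\gamma,t,g,f)\in\cS$ near $z_*$ satisfies
\begin{equation}\label{eqn:slice}
(g,f)=\psi_g^*\,\Sigma(\gamma,t).
\end{equation}
For (1), make the path $\Sigma(\gamma,\cdot)$ horizontal by the family of diffeomorphisms that equals $\psi_g$ at time $t$. For (2), equation (\ref{eqn:slice}) shows that near $t_*$ every horizontal path through $z_*$ is of this form. So the set of times at which two horizontal paths agree is open, and it is clearly closed.
\end{proof}

\section{A priori estimates}\label{sec:estimates}

In this section we prove the compactness results that let us continue a path all the way to $t=0$.

We use the Cheeger--Gromov compactness theorem in the following form; see e.g.\ \cite{anderson}. Bounds on curvature and injectivity radius give harmonic charts of uniform size in which the metric is bounded in $W^{2,q}$ for all $q<\infty$, hence in $C^{1,\alpha}$. A sequence of complete pointed manifolds with bounded curvature, and with injectivity radius bounded below at the basepoints, subconverges in the pointed $C^{1,\alpha}$ topology. If the volumes are bounded above and the global injectivity radii are bounded below, then the diameters are bounded and the convergence is by diffeomorphisms. The convergence is smooth if all derivatives of the curvature are bounded.

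\subsection{A Bochner formula}

The next lemma is local and does not use the Einstein equation.

\begin{lem}\label{lem:bochner}
Let $f$ be a map between Riemannian $3$-manifolds with $\|df\|<1$ and $\cE=0$, where $t=1$. Let $K_{ij}$ and $\bar K_{ij}$ be the curvatures of the planes $e_i\wedge e_j$ and $\bar e_i\wedge\bar e_j$. Then
\[
\Delta u\ge|\nabla u|^2+|\nabla df|^2+\sum_{i\ne j}\lambda_i\lambda_j\big(s_i^2K_{ij}-s_i^2s_j^2\bar K_{ij}\big).
\]
\end{lem}

\begin{proof}
Put $C_{ijk}=\langle f_{ij},f_k\rangle$, which is symmetric in $i,j$. We have $u_j=\sum H^{ik}C_{ijk}$ and, at the chosen point, $\nabla_jH^{ik}=\lambda_i\lambda_k(C_{ijk}+C_{kji})$. Differentiating $u_j$ and $\tau$ gives
\begin{align*}
\sum_j\lambda_ju_{jj}&=\sum_{i,j}\lambda_i\lambda_j\big(\langle\nabla_jf_{ij},f_i\rangle+|f_{ij}|^2\big)+\sum_{i,j,k}\lambda_i\lambda_j\lambda_k(C_{ijk}+C_{kji})C_{ijk},\\
\sum_i\lambda_i\langle\nabla_i\tau,f_i\rangle&=\sum_{i,j}\lambda_i\lambda_j\langle\nabla_if_{jj},f_i\rangle+2\sum_{i,j,k}\lambda_i\lambda_j\lambda_kC_{ijk}C_{kji}.
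\end{align*}
By (\ref{eqn:E}) we have $\tau=df(\nabla u)$, so the left side of the second line equals $\sum\mu_iu_{ii}+|\nabla u|^2$. For $i\neq j$ the Ricci identity gives
\[
\langle\nabla_jf_{ij}-\nabla_if_{jj},f_i\rangle=s_i^2K_{ij}-s_i^2s_j^2\bar K_{ij}.
\]
Subtract the second line from the first. Since $\lambda_i-\mu_i=1$, the result is
\begin{align*}
\Delta u-|\nabla u|^2={}&\sum_{i,j}\lambda_i\lambda_j|f_{ij}|^2+\frac12\sum_{i,j,k}\lambda_i\lambda_j\lambda_k(C_{ijk}-C_{kji})^2\\
&+\sum_{i\ne j}\lambda_i\lambda_j\big(s_i^2K_{ij}-s_i^2s_j^2\bar K_{ij}\big).
\end{align*}
The lemma follows because $\lambda_i\ge1$.
\end{proof}

Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of $\mu_1,\mu_2,\mu_3$.

\begin{cor}\label{cor:bochner}
Let $(g,f)$ be a solution for $(\gamma,t)$, where $t>0$ and $\gamma$ has curvature at most $-b<0$.
\begin{enumerate}
\item $\int\sigma_2\le6t^2b^{-1}\vol(g)$.
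\item If $\vol(g)\le D$ and $\inj(g)\ge1/D$, then there is $C=C(D)$ such that, for every $\Omega\subset M$ of positive volume,
\[
\sup u\le C\int u\qquad\text{and}\qquad\sup u\le\frac C{\vol(\Omega)}\Big(1+\int_\Omega u\Big).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:bochner} with the target metric $t^2\gamma$. By (\ref{eqn:K}) we have $\lambda_i\lambda_jK_{ij}=-(1+s_k^2)\ge-2$. Hence
\[
\Delta u\ge|\nabla u|^2+2bt^{-2}\sigma_2-4\sum s_i^2 .
\]
Integrating gives (1) and also $\int|\nabla u|^2\le12\vol(g)$.

Since $\sum s_i^2\le-\log L=2u$, we have $\Delta u\ge-8u$. The first bound in (2) is then the mean value inequality for nonnegative subsolutions \cite[Thm.\ 9.20]{GT}, applied in harmonic charts. The Poincar\'e constant of $g$ is bounded in terms of $D$, so the mean $\bar u$ of $u$ satisfies
\[
\bar u\,\vol(\Omega)\le\int_\Omega u+\int|u-\bar u|\le\int_\Omega u+C .
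\]
The second bound follows from this and the first.
\end{proof}

\subsection{A Liouville theorem}

\begin{lem}\label{lem:liouville}
Let $f:\R^3\to\R^3$ be a smooth map that satisfies $\cE=0$ for the Euclidean metrics and some $t\geq0$. If $df$ is bounded and $\|t\,df\|\le\theta<1$, then $f$ is affine.
\end{lem}

\begin{proof}
For $t=0$ the entries of $df$ are bounded harmonic functions. Otherwise we replace $f$ by $tf$ and assume $t=1$, so that $p=df$ takes values in the compact convex set $\mathcal K=\{\|p\|\le\theta\}$. The equation is $\Div\Phi(p)=0$ with $\Phi(p)=LpH^{-1}$. Constants below depend only on $\theta$. Lemma \ref{lem:bochner} gives
\begin{equation}\label{eqn:sub}
\Delta u\ge|\nabla p|^2 .
\end{equation}
Let $B_r$ be the ball of radius $r$ about the origin, and put $E(r)=r^{-1}\int_{B_r}|\nabla p|^2$.

\paragraph{Claim 1.} $E(r)\to0$ as $r\to\infty$.

The mean $m(r)$ of $u$ over $\partial B_r$ satisfies $m'(r)=(4\pi r^2)^{-1}\int_{B_r}\Delta u$. By (\ref{eqn:sub}), $m$ is nondecreasing and $m(2r)-m(r)\ge E(r)/8\pi$. The claim follows since $u$ is bounded.

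\paragraph{Claim 2.} For every constant matrix $p_0\in\mathcal K$, we have $E(r)\le Cr^{-3}\int_{B_{2r}}|p-p_0|^2$.

Let $H_0,L_0,u_0$ be the values of $H,L,u$ at $p_0$, and let $v(x)=f(x)-p_0x$. By Taylor's theorem,
\[
\Phi(p)=\Phi(p_0)+D\Phi(p_0)\,dv+R_1,\qquad u=u_0+\dot u+R_2,\qquad|R_i|\le C|p-p_0|^2,
\]
where $\dot u=\Div(H_0^{-1}p_0^Tv)$. Linearizing the identity (\ref{eqn:E}) at the linear map $p_0$ gives
\[
\Div\big(D\Phi(p_0)\,dv\big)=L_0(I-p_0p_0^T)^{-1}\Big(\sum H_0^{ij}v_{ij}-p_0\nabla\dot u\Big).
\]
The left side equals $-\Div R_1$. Multiply by $p_0^T$ and take the divergence. Since $p_0^T(I-p_0p_0^T)^{-1}=H_0^{-1}p_0^T$ and $H_0^{-1}p_0^Tp_0=H_0^{-1}-I$, we obtain
\[
-\Div(p_0^T\Div R_1)=L_0\sum_{i,j}\big(H_0^{ij}\dot u_{ij}-(H_0^{ij}-\delta_{ij})\dot u_{ij}\big)=L_0\,\Delta\dot u .
\]
Thus $\Delta u=\Delta R_2-L_0^{-1}\Div(p_0^T\Div R_1)$. Multiply by a nonnegative cutoff function that equals 1 on $B_r$, is supported in $B_{2r}$, and has second derivatives at most $Cr^{-2}$. Integrating by parts twice and using (\ref{eqn:sub}) proves the claim.

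\paragraph{Claim 3.} There are $\delta>0$ and $\eta\in(0,\frac14)$ such that $E(r)\le\delta$ implies $E(\eta r)\le\frac12E(r)$.

Given Claim 2, this is the blow-up argument of Giusti--Miranda \cite{GM}. Suppose that for some $\eta$ no $\delta$ works. After rescaling, there are solutions with differentials $p_n$ in $\mathcal K$ such that $\delta_n^2:=E_n(1)\to0$ and $E_n(\eta)>\frac12\delta_n^2$. Let $\bar p_n\in\mathcal K$ be the mean of $p_n$ on $B_1$, and put $w_n=(p_n-\bar p_n)/\delta_n$. Along a subsequence $\bar p_n\to\bar p$, and $w_n\to w$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$, with $\|w\|_{W^{1,2}}\le C$.

Differentiating the equation shows that each column $y$ of $w_n$ solves $\Div(D\Phi(p_n)\,dy)=0$. The coefficients converge in $L^2$ to $D\Phi(\bar p)$. So the columns of $w$ solve a system with constant coefficients, which is strongly elliptic by Lemma \ref{lem:basic}(4). Hence $|\nabla w|\le C$ on $B_{1/2}$. Apply Claim 2 with $p_0$ the mean of $p_n$ on $B_{2\eta}$. This gives
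\[
\limsup E_n(\eta)/\delta_n^2\le C\eta^{-3}\eta^5=C\eta^2,
\]
with $C$ independent of $\eta$. For small $\eta$ this is a contradiction, which proves the claim.

\medskip
Fix $r$. For large $j$, Claim 1 allows us to apply Claim 3 $j$ times, starting from the radius $\eta^{-j}r$. So $E(r)\le2^{-j}\delta$ for all large $j$, and $p$ is constant.
\end{proof}

\subsection{Compactness of solutions}

\begin{prop}\label{prop:compact}
Let $(g_n,f_n)$ be solutions for $(\gamma,t_n)$ with $t_n\in[0,1]$ and $t_n\to t_0$. Assume that for some $D$,
\[
\vol(g_n)\le D,\qquad\inj(g_n)\ge1/D,\qquad u_n\le D,\qquad|df_n|\le D .
\]
Then, along a subsequence and after pulling back by diffeomorphisms, $(g_n,f_n)$ converges smoothly to a solution for $(\gamma,t_0)$.
\end{prop}

\begin{proof}
The curvature of $g_n$ is bounded by (\ref{eqn:K}), so we have harmonic charts with uniform $C^{1,\alpha}$ bounds. The bound on $u_n$ gives $s_1\le\theta$ for a fixed $\theta<1$.

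We claim that $\Lambda_n=\max|\nabla df_n|$ is bounded. Suppose instead that $\Lambda_n\to\infty$, with the maximum attained at $x_n$. Multiply both $g_n$ and $\gamma$ by $\Lambda_n^2$. This preserves $H$, $|df_n|$ and the equation $\cE=0$, and it makes $\max|\nabla df_n|=1$. In rescaled charts about $x_n$ and $f_n(x_n)$, both metrics converge to the Euclidean metric in $C^{1,\alpha}_{loc}(\R^3)$, and $f_n$ is bounded in $C^2_{loc}$.

We may therefore read $\cE=0$ as a linear system for $f_n$ whose coefficients and right-hand side are bounded in $C^\alpha_{loc}$. It is uniformly elliptic by Lemma \ref{lem:basic}(4), so the Schauder estimates \cite{DN} bound $f_n$ in $C^{2,\alpha}_{loc}$. A subsequence converges in $C^2_{loc}$ to a solution $f:\R^3\to\R^3$ of $\cE=0$ with $|\nabla df|(0)=1$. It is smooth by elliptic regularity. This contradicts Lemma \ref{lem:liouville} and proves the claim.

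Without rescaling, the same Schauder estimate now bounds $f_n$ in $C^{2,\alpha}$. By (\ref{eqn:system}), $\Ric(g_n)$ is a smooth function of $g_n$, $f_n$ and $df_n$, and the Ricci operator is elliptic in harmonic coordinates. Applying the Schauder estimates to the two equations in turn bounds all derivatives of $g_n$ and $f_n$. So a subsequence converges smoothly modulo diffeomorphisms. The limit is admissible, since $s_1\le\theta$ and a smooth limit of homotopy equivalences is a homotopy equivalence.
\end{proof}

\subsection{Almost hyperbolic metrics do not collapse}

The following lemma is needed only at $t=0$. Its proof follows the J{\o}rgensen--Thurston description of hyperbolic 3-manifolds of bounded volume \cite[Ch.\ 5]{thurston}.

\begin{lem}\label{lem:noncollapse}
Let $g_n$ be metrics on $M$ with curvature in $[-2,0)$, bounded volume, and $\int|P_{g_n}-I|\,dv_{g_n}\to0$. Then $\inj(g_n)$ is bounded away from $0$. Moreover, after pulling back by diffeomorphisms, a subsequence converges in $C^{1,\alpha}$ to a hyperbolic metric.
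\end{lem}

\begin{proof}
Any pointed $C^{1,\alpha}$ limit of the $g_n$ satisfies $\Ric=-2g$ weakly in harmonic charts, so it is smooth and hyperbolic. It therefore suffices to prove the first assertion. Suppose that $\inj(g_n)\to0$ along a subsequence. By passing to a double cover we may assume that $M$ is orientable.

By the Margulis lemma there are points $x_n$ at which the injectivity radius of $g_n$ is at least a universal constant \cite[\S2.5]{buser-karcher}. A subsequence of $(M,g_n,x_n)$ converges to a complete orientable hyperbolic manifold $N$ of finite volume. It is noncompact because $\inj(g_n)\to0$. Let $N_0\subset N$ be obtained by truncating the cusps, so that $\partial N_0$ is a nonempty union of tori. Let $\phi_n$ be the almost isometric embeddings into $M$, defined on larger and larger compact subsets of $N$, that are given by the convergence. We use the following property.
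\begin{itemize}
\item[$(*)$] If $c$ is an essential loop in $N_0$, then $\phi_n(c)$ is essential in $M$ for all large $n$.
\end{itemize}
Indeed, in nonpositive curvature a null-homotopic loop of length $l$ contracts within distance $l$ of its basepoint, as one sees by coning in the universal cover. For large $n$, such a null-homotopy of $\phi_n(c)$ would pull back to $N$.

The manifold $M$ is irreducible because its universal cover is $\R^3$, and $\pi_1M$ contains no $\mathbb Z^2$ by Preissmann's theorem. So every embedded torus in $M$ is compressible, and hence lies in a ball or bounds a solid torus \cite[\S1.2]{hatcher}. By $(*)$, for large $n$ no component of $\phi_n(\partial N_0)$ lies in a ball, so each bounds a solid torus. By $(*)$ applied to a nontrivial commutator, none of these solid tori contains $\phi_n(N_0)$. They are therefore the closures of the complementary components of $\phi_n(N_0)$, and $M$ is a Dehn filling of $N_0$.

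By $(*)$ again, each slope on each cusp is the filling slope for only finitely many $n$. Thurston's Dehn filling theorem \cite[\S5.8]{thurston} then says that for large $n$ the filled manifold has a hyperbolic metric in which the cores of the solid tori are geodesics, with lengths tending to 0. All these are hyperbolic metrics on $M$, so they are isometric by Mostow rigidity \cite{mostow}. This is a contradiction.
\end{proof}

\section{Proof of Main Theorem}

Theorem \ref{thm:retract} will follow quickly from the next proposition.

\begin{prop}[Global continuation]\label{prop:global}
Every solution for $(\gamma,1)$ lies on a unique horizontal path defined for $t\in[0,1]$. The solution at time $t$ depends continuously on $t$, $\gamma$ and the initial solution.
\end{prop}

Uniqueness is Proposition \ref{prop:local}(2). Once existence is known, continuity follows as for ordinary differential equations, by covering a given path with finitely many of the neighborhoods in Proposition \ref{prop:local}(1).

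For existence, suppose that the maximal horizontal path $(g_t,f_t)$ reaches down only to an interval $(t_0,1]$ with $t_0\ge0$. We will find $t_n\downarrow t_0$ along which the hypotheses of Proposition \ref{prop:compact} hold. Then pullbacks $\psi_n^*(g_{t_n},f_{t_n})$ subconverge to a solution for $(\gamma,t_0)$. By Proposition \ref{prop:local}(1), one of them lies on a horizontal path defined on an open interval containing $t_0$. Pulling back by $\psi_n^{-1}$ extends the original path past $t_0$, which is a contradiction.

In the estimates below, constants may depend on $\gamma$, $t_0$ and the initial solution, but not on $t$.

\subsection{The volume bound}

For a solution, $\scal=-2\tr T=-2L(3+2\sigma_1)$. Hence
\[
\cI(t):=-\tfrac14\cF_t(g_t,f_t)=\int L(1+\sigma_1)>0 .
\]
Since $(g_t,f_t)$ is critical for $\cF_t$, only the explicit dependence on $t$ contributes to the derivative of $\cI$. For fixed $(g,f)$ we have $t\,\partial_tL=-2L\sigma_1$, so
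\begin{equation}\label{eqn:monotone}
t\,\cI'(t)=\int L\sigma_1\ge0 .
\end{equation}
Moreover, $\sigma_3\le\sigma_1\sigma_2$ gives
\begin{equation}\label{eqn:sigma}
L^{-1}=1+\sigma_1+\sigma_2+\sigma_3\le(1+\sigma_1)(1+\sigma_2).
\end{equation}
By Jensen's inequality and Corollary \ref{cor:bochner}(1),
\[
\cI(1)\ge\cI(t)\ge\int\frac1{1+\sigma_2}\ge\frac{\vol(g_t)}{1+6/b}.
\]
So for all $t\in(t_0,1]$ we have
\begin{equation}\label{eqn:volume}
\vol(g_t)\le C\qquad\text{and}\qquad\int\sigma_2\le Ct^2 .
\end{equation}

\subsection{Case: \texorpdfstring{$t_0>0$}{t0>0}}

Admissibility gives $\|df_t\|\le1/t_0$. In negative curvature the injectivity radius is half the length of the shortest essential loop. Since $f_t$ is a homotopy equivalence, $\inj(g_t)\ge t_0\inj(\gamma)$.

It remains to bound $u$. The map $f_t$ is surjective, so the area formula gives
\[
\int s_2\ge\int s_1s_2s_3\ge t_0^3\vol(\gamma).
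\]
Since $s_2<1$ and the volume is bounded, there is $\delta>0$, independent of $t$, such that $\Omega=\{s_2\ge\delta\}$ has volume at least $\delta$. On $\Omega$ we have $\mu_2\ge\delta^2$, and so
\[
u=\tfrac12\sum\log(1+\mu_i)\le\tfrac32\mu_1\le\tfrac32\delta^{-2}\sigma_2 .
\]
By (\ref{eqn:volume}), $\int_\Omega u\le C$. Corollary \ref{cor:bochner}(2) now bounds $u$. So Proposition \ref{prop:compact} applies to any sequence $t_n\downarrow t_0$.

\subsection{Case: \texorpdfstring{$t_0=0$}{t0=0}}

Since $\cI$ is positive and $\int_0^1dt/t=\infty$, equation (\ref{eqn:monotone}) gives a sequence $t_n\downarrow0$ along which $\int L\sigma_1\to0$. Write $(g_n,f_n)$ for the corresponding solutions. By (\ref{eqn:sigma}) and $L(1+\sigma_1)\le1$, we have $1-L\le L\sigma_1+\sigma_2$. With (\ref{eqn:volume}) this yields
\begin{equation}\label{eqn:Lto1}
\int(1-L_n)\to0 .
\end{equation}
By (\ref{eqn:K}), $|P-I|\le Cs_1^2\le C(1-L)$. So Lemma \ref{lem:noncollapse} applies. Thus $\inj(g_n)$ is bounded below, and after passing to a subsequence and pulling back by diffeomorphisms, $g_n$ converges in $C^{1,\alpha}$ to a hyperbolic metric. By (\ref{eqn:Lto1}), the volume of $\{u_n\le1\}$ is bounded below for large $n$. So $u_n$ is bounded by Corollary \ref{cor:bochner}(2).

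It remains to bound $df_n$. Since $M$ is hyperbolic, $\Out(\pi_1M)$ is finite by Mostow rigidity. We may therefore assume that all the $f_n$ are homotopic to one smooth map. By Lemma \ref{lem:basic}(2), $f_n$ is harmonic for the metric $\hat g_n$. As the target is negatively curved, $f_n$ minimizes the $\hat g_n$-energy in its homotopy class \cite{hartman}. The metrics $\hat g_n$ and $g_n$ are uniformly equivalent to a fixed metric, because $u_n$ is bounded. Hence $\int|df_n|^2\le C$.

The bound on $u_n$ also gives $u_n\le C\sum s_i^2=Ct_n^2|df_n|^2$. By Corollary \ref{cor:bochner}(2),
\[
t_n^2\sup|df_n|^2\le2\sup u_n\le C\int u_n\le Ct_n^2 .
\]
So $df_n$ is bounded and Proposition \ref{prop:compact} applies. This completes the proof of Proposition \ref{prop:global}. \qed

\subsection{The retraction}

\begin{proof}[Proof of Theorem \ref{thm:retract}]
Given $g\in\Met^{<0}(M)$, let $(g_t,f_t)$, $t\in[0,1]$, be the horizontal path for $\gamma(g)$ with $(g_1,f_1)=(\eps(g)^{-2}g,\id)$, provided by Lemma \ref{lem:start} and Proposition \ref{prop:global}. Each $g_t$ is negatively curved by (\ref{eqn:K}), and $g_0$ is hyperbolic. Define
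\[
\Psi(g,r)=\begin{cases}\eps(g)^{-4r}g&0\le r\le\frac12,\\ g_{2-2r}&\frac12\le r\le1.\end{cases}
\]
This is a continuous homotopy in $\Met^{<0}(M)$ from the identity to a map with values in $\Hyp(M)$.

For $\phi\in\Diff(M)$, the family $(\phi^*g_t,\phi^{-1}f_t\phi)$ is a horizontal path for $\phi^*\gamma(g)=\gamma(\phi^*g)$, and it starts at the initial solution assigned to $\phi^*g$. By uniqueness, $\Psi(\phi^*g,r)=\phi^*\Psi(g,r)$.

Suppose that $g$ is hyperbolic, so that $\gamma(g)=cg$ for a constant $c$. For constant $\varrho>0$, the pair $(\varrho g,\id)$ is a solution exactly when $y=t^2c/\varrho$ lies in $[0,1)$ and $\varrho^{-1}=(1+y)(1-y)^2$. Eliminating $\varrho$ gives
\[
t^2c=\frac y{(1+y)(1-y)^2}.
\]
The right side is a diffeomorphism $[0,1)\to[0,\infty)$. So these solutions form a path, which is horizontal and contains the initial solution. By uniqueness, $\Psi(g,r)$ is a constant multiple of $g$ for all $r$, and $\Psi(g,1)=g$.

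Finally, for every $g$, multiply $\Psi(g,r)$ by the constant that makes its volume equal to $(1-r)\vol(g)+r\vol(\Psi(g,1))$. This preserves continuity, equivariance, negativity of the curvature, and the maps at $r=0$ and $r=1$. The new homotopy fixes $\Hyp(M)$ pointwise, so it is the required strong deformation retraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
If $\Met^{<0}(M)$ is nonempty, then by Theorem \ref{thm:retract} so is $\Hyp(M)$, and the two spaces are homotopy equivalent. The second is contractible by \cite{gabai} and \cite[Thm.\ 1.2]{bamler-kleiner}. This proves Theorem \ref{thm:main}.

An equivariant deformation retraction preserves fixed sets, which gives Corollary \ref{cor:main}(1). It also descends to the quotient by any subgroup of $\Diff(M)$. By Mostow rigidity, the image of $\Hyp(M)$ in $\mathcal T^{<0}(M)$ is a single point, and the group of homotopy classes of diffeomorphisms is $\Out(\pi_1M)$. This gives (2).
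\end{proof}

\end{document}
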